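# The cohomology of the moduli space of stable sheaves on a surface of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a very general surface of degree at least 5 in $\mathbb P^3$. More generally, let it be a very general member of a family, with at least two moduli, of simply connected surfaces with very ample canonical class. I show that for every rank $r\ge2$ and all large $c_2$ the cohomology of the moduli space of semistable sheaves on $S$ contains a shifted copy of the cohomology of a Hilbert scheme of points on an $r$-sheeted spectral cover of $S$. These classes are not tautological. They give a lower bound for the total Betti number, whose exponent in rank 2 is that of the Vafa–Witten formula. There is a similar bound for the moduli space of stable vector bundles.

## Introduction

For large $c_2$ the moduli space of stable sheaves on a surface is irreducible, by work of Gieseker and Li [GL] and O'Grady [O]. For rank 2 and $c_1=K$ on a very general quintic, Nijsse [N] showed that $c_2\ge16$ suffices, and Mestrano and Simpson [MS2] removed the bound. The next question is the cohomology of these spaces. J. Li [Li] found $b_1$ and $b_2$ in rank 2, and Coskun and Woolf [CW] conjectured the limit of each $b_i$. These statements concern a fixed degree, whereas the dimension grows with $c_2$.

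When $-K$ is effective, the whole cohomology of a smooth compact moduli space is generated by tautological classes ([ES], [Ma]). For surfaces of general type there is the prediction of Vafa and Witten [VW], which Göttsche and Kool [GK] restated in terms of virtual Euler characteristics. But the moduli spaces can be singular, and a virtual invariant then gives no direct information on their Betti numbers.

In this paper I construct a large part of the actual cohomology. Let $S$ be as in the abstract, with Euler number $e$, and let $Y\to S$ be a smooth spectral cover of degree $r$ in the total space of $K$. The Euler number of $Y$ is
$$c=re+(r^3-r)K^2 .$$
There is an $n_0$ such that, for every $c_2=n_0+k$ with $k\geq0$, the cohomology of the Gieseker–Maruyama space $\overline M$ contains a copy of $H^*(Y^{[k]})$, centred at the middle degree. The same holds for intersection cohomology. For $\overline M$, and for its open subset $M$ of $\mu$-stable bundles, I obtain
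$$\liminf_{c_2\to\infty}\frac{\log\dim H^*(\overline M)}{\sqrt{c_2}}\ge\pi\sqrt{\tfrac23\,c}\,,\qquad 
\liminf_{c_2\to\infty}\frac{\log\dim H_c^*(M)}{\sqrt{c_2}}\ge\pi\sqrt{\tfrac23(r^3-r)K^2}\,.$$
For the spaces of [N] the two constants $c$ and $(r^3-r)K^2$ are 140 and 30. The precise statement is theorem (3.4).

The classes are vanishing cycles. In §1 I find a smooth member of the family with a spectral cover that carries an extra line bundle. In §2 its direct image turns out to be an isolated singular point of one moduli space, and to produce a singular locus $Y^{[k]}$ in each of the later ones. In §3 the monodromy around this member gives the bounds.

Several of the ideas are borrowed. Obstructed bundles were described by spectral covers by Donaldson [Do] and, on the quintic, in [MS1]; see also [TT]. Physicists count states by means of a line bundle on a divisor together with points on it, so that the Euler number of the divisor governs the growth ([MSW], [DM]). The line bundle is found by a variant of Green's density argument [CHM], with the Ax–Schanuel theorem used as in [BKU] and [KU].

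One may ask whether the exponents above are exact. I prove no upper bound, and remark (3.5) gives the evidence in rank 2. The number $n_0$ is not effective, and the method says nothing about rigid surfaces.

## §1 The spectral covers of the surface

I work over $\mathbb C$, and cohomology has rational coefficients unless stated otherwise. Let $\mathcal S\to T$ be a smooth projective family of surfaces over a smooth irreducible quasi-projective variety. Assume:

**(A)** the fibres $S=S_t$ are simply connected and their canonical class $K$ is very ample;

**(B)** the Kodaira–Spencer map has rank at least 2 at some point.

The smooth surfaces of a given degree $\ge5$ in $\mathbb P^3$ form such a family. Put $\chi=\chi(\mathcal O_S)$. Fix $r\ge2$, a relatively ample line bundle $H$ and a line bundle $\Lambda$ on $\mathcal S$.

Let $\overline M(n)\to T$ be the relative moduli space of Gieseker $H$-semistable sheaves of rank $r$ with determinant $\Lambda$ and $c_2=n$ (see [HL]). It is projective over $T$. Let $M(n)$ be the open subset of $\mu$-stable vector bundles. The fibres $\overline M_t(n)$ have expected dimension
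$$d=d(n)=2rn-(r-1)\Lambda^2-(r^2-1)\chi .$$

Until theorem (3.4) I assume that $\dim T=2$ and that the Kodaira–Spencer map is everywhere injective. After shrinking $T$, I also fix a nowhere vanishing linear form $\varepsilon$ on the vector bundle with fibres $H^0(S_t,rK)$.

Let $X$ be the total space of $K$, and let $y$ be the tautological section. It can also be read as a holomorphic 2-form $\lambda$ on $X$. A *spectral cover* $\pi:Y\to S$ is a surface in $X$ with equation
$$y^r+g_2y^{r-2}+\dots+g_r=0,\qquad g_i\in H^0(S,iK).$$
We have $K_Y=\pi^*(rK)$ and $\pi_*\mathcal O_Y=\bigoplus_{i=0}^{r-1}\mathcal O(-iK)$. Put
$$p=\sum_{i=2}^r h^0(iK)=(r-1)\chi+\tfrac16(r^3-r)K^2 .$$

Let $Z_0$ be the variety of those $z=(t,g_2,\dots,g_r)$ for which $\varepsilon(g_r)=1$ and $Y=Y_z$ is smooth. It is irreducible, and smooth over $T$ with fibres of dimension $p-1$. A tangent vector is *vertical* if it is tangent to a fibre. Every fibre contains *cyclic* points, where $g_2=\dots=g_{r-1}=0$ and the curve $D=\{g_r=0\}$ is smooth.

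The spaces
$$P=\ker\big(\pi_*:H^2(Y)\to H^2(S)\big)$$
form a polarized variation of Hodge structure on $Z_0$. Let $\rho$ be its rank and $F^\bullet$ its Hodge filtration. For a tangent vector $v$, let $\theta_v:P^{i,j}\to P^{i-1,j+1}$ be the derivative of the period map. It is cup product with the Kodaira–Spencer class $\xi_v\in H^1(T_Y)$, and it is skew for the intersection form. Since $y$ has trace zero, $\lambda$ restricts to a non-zero element of $P^{2,0}$.

**Proposition (1.1)** *The surface $Y$ is simply connected, $\pi_*:H^2(Y,\mathbb Z)\to H^2(S,\mathbb Z)$ is surjective, and $e(Y)=c=re+(r^3-r)K^2$. Moreover $\dim P^{2,0}=p$ and $\dim P^{1,1}>2p$.*

*Proof.* The sections $\sum_{i=0}^r g_iy^{r-i}$ embed $X$ in a projective space. By the Lefschetz theorem for smooth quasi-projective varieties [GM, II.1.2], the pair formed by $X$ and a general hyperplane section is 2-connected. A substitution $y\mapsto\alpha y+\beta$, with $\alpha\in\mathbb C^*$ and $\beta\in H^0(K)$, turns that section into some $Y_z$. As $X$ retracts onto $S$, the first two claims follow.

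At a cyclic point we have $e(Y)=re-(r-1)e(D)$ and $e(D)=-r(r+1)K^2$, which gives $c$. The formula for $\pi_*\mathcal O_Y$ gives $\dim P^{0,2}=p$. Finally $\rho=c-e$, and by Noether's formula
$$\dim P^{1,1}-2p=\rho-4p=(r-1)\Big(8\chi+\big(\tfrac{r(r+1)}3-1\big)K^2\Big)>0.\qquad\square$$

**Proposition (1.2)** *There is a dense Zariski open set $Z\subset Z_0$ at whose points the following hold.*

(a) *$\theta_v\lambda=0$ if and only if $v$ is vertical.*

(b) *The map $\theta_v:P^{2,0}\to P^{1,1}$ is non-zero for every $v\ne0$.*

(c) *The Galois closure of $Y\to S$ has group $\mathfrak S_r$.*

*Proof.* For fixed $t$, the form $\lambda$ pulls back from $X$ to a holomorphic 2-form on the total space of the family of covers. So $\theta_v\lambda=0$ for vertical $v$. Conditions (a) and (b) are therefore open, and I check them at a cyclic point.

Put $\mathcal T=T_S(-\log D)$. The eigensheaves of the covering group give
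$$\pi_*T_Y=\bigoplus_{j=0}^{r-2}\mathcal T(-jK)\ \oplus\ T_S((1-r)K).$$
A section $\sigma\in H^0(S,rK)\subset H^0(K_Y)$ is locally the 2-form $\sigma\,dx_1dx_2/(ry^{r-1})$. The covering group acts on it by a non-trivial character, so it lies in $P^{2,0}$. On each summand, cup product with this form is multiplication by $\sigma$. The form $\lambda$ corresponds to $\sigma=-rg_r$.

Let $v$ be non-vertical, with image $\kappa\neq0$ in $H^1(T_S)$. After adding a vertical vector we may assume that $v$ is tangent to the cyclic locus. Then $\xi_v$ lies in $H^1(\mathcal T)$ and maps to $\kappa$. Multiplication by $g_r$ is the composite $\mathcal T\subset T_S\subset\mathcal T(D)$. The second inclusion has cokernel $T_D(D)=\mathcal O_D(-K)$, which has no sections, so it is injective on $H^1$. This proves (a).

For (b) we may now take $v$ vertical, say $v=(\dot g_2,\dots,\dot g_r)\ne0$ with $\varepsilon(\dot g_r)=0$. Then $\dot g_i|_D\ne0$ for some $i$. Put $j=r-i$. Up to sign, the component $\xi$ of $\xi_v$ in $H^1(\mathcal T(-jK))$ is the coboundary of $\dot g_i|_D$ for the sequence
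$$0\to\mathcal T(-jK)\to T_S(-jK)\to\mathcal O_D(iK)\to0 .$$
Since $H^0(T_S)=0$, we get $\xi\ne0$.

The rest is a Koszul argument as in [LPW]. The bundle $\mathcal T((r+1)K)=\Omega^1_S(\log D)$ has no sections, because $S$ is regular and $D$ is irreducible. Hence $H^0(\mathcal T(sK))=0$ for $s\le r+1$. Choose three sections of $K$ without common zero. By their Koszul complex, the cokernel of $\mathcal T(sK)\to\mathcal T((s+1)K)^{\oplus3}$ embeds in $\mathcal T((s+2)K)^{\oplus3}$. So for $s\le r-1$ this map is injective on $H^1$. Applying this $r$ times, we find $\sigma\in H^0(rK)$ with $\sigma\xi\ne0$. This proves (b).

For general $z$ the discriminant is a reduced curve, by Bertini's theorem. The loops around it then act on the sheets by transpositions. These loops generate the fundamental group of its complement, since $S$ is simply connected. A transitive group generated by transpositions is $\mathfrak S_r$, which gives (c). $\square$

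**Lemma (1.3)** *The Zariski closure of the monodromy group of $P$ contains $SO(P)$.*

*Proof.* Fix $t$ and embed $X$ as in (1.1). Its closure has one extra point, which lies on exactly the hyperplanes with $g_0=0$. Take a general pencil. One member $Y_\infty\subset X$ has $g_0=0$, and the others are compact with at most one node. The sections with $g_0=0$ still embed $X$, so $Y_\infty$ is smooth and simply connected.

Let $\tilde X$ be the blow-up of $X$ along the base curve, and put $X'=\tilde X\setminus Y_\infty$. Then $X'\to\mathbb C$ is a proper Lefschetz fibration, so the vanishing cycles span the kernel of $H_2(Y)\to H_2(X')$. As $H_1(Y_\infty)=0$, the map $H_2(X')\to H_2(\tilde X)=H_2(S)\oplus\mathbb Q$ is injective. A class $\alpha\in H_2(Y)$ has image $(\pi_*\alpha,\ rK\cdot\pi_*\alpha)$. So the vanishing cycles span $P$. They form one orbit under monodromy, because the dual variety is irreducible.

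An algebraic group generated by the reflections in an orbit that spans $P$ is finite or equal to $O(P)$ [De, 4.4.2]. Here it is not finite. Otherwise the theorem of the fixed part would make the Hodge structure locally constant, contrary to (1.2)(b) at a cyclic point. Finally, the substitutions $y\mapsto\alpha y+\beta$ form a connected group, and carry the $Y_z$ onto a dense set of hyperplane sections. So the monodromy over the fibre of $Z_0$ has finite index in that of the pencil. $\square$

Let $\mathcal P$ be the total space of the algebraic flat bundle $P\otimes\mathcal O_Z$. A point of $Z$ is *Hodge generic* if its Mumford–Tate group is the generic one. Such points are dense in the classical topology. Over a small ball $B\subset Z$, parallel transport identifies $\mathcal P$ with $B\times P_{\mathbb C}$. Let $\mathrm{pr}$ be the projection to $P_{\mathbb C}$.

**Lemma (1.4)** *Let $\mathcal V\subset\mathcal P$ be a closed algebraic subset, stable under scalars, with $\dim\mathcal V\le\rho$. Let $(z_1,\gamma_1)\in\mathcal V$, where $z_1$ is Hodge generic and $\gamma_1^2\ne0$. Then $(z_1,\gamma_1)$ is an isolated point of $\mathcal V\cap\mathrm{pr}^{-1}(\gamma_1)$.*

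*Proof.* I use the Ax–Schanuel theorem in the form [BCFN, theorem A]. Let $G$ be semisimple, and let $\Pi$ be an algebraic principal $G$-bundle with a flat algebraic connection whose monodromy is Zariski dense. Let $V\subset\Pi$ be an algebraic subvariety, and let $A$ be an irreducible analytic subset of the intersection of $V$ with a horizontal leaf. If $\dim V<\dim A+\dim G$, then $A$ projects into an irreducible algebraic subvariety of the base over which the monodromy is not Zariski dense.

Take $G=SO(P_{\mathbb C})$. After passing to an étale double cover if necessary, the monodromy is a Zariski dense subgroup of $G$, by (1.3). Let $\Pi$ be the bundle of oriented isometries $u:P_{\mathbb C}\to\mathcal P_z$, and put $V=\{u\mid u\gamma_1\in\mathcal V\}$. The map $u\mapsto u\gamma_1$ has fibres of dimension $\dim G-(\rho-1)$. Its image is the set of vectors of square $\gamma_1^2$, which meets the cone $\mathcal V$ in dimension at most $\rho-1$. So $\dim V\le\dim G$.

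If the point were not isolated, we would therefore get a subvariety $Z_1\ni z_1$ of positive dimension whose connected algebraic monodromy group $G_1$ is a proper subgroup of $G$. By André's theorem [An], the connected monodromy group of a polarized variation is a normal subgroup of its generic Mumford–Tate group. Applied to $Z$, this shows that the Mumford–Tate group at $z_1$ contains $G$. Applied to a resolution of $Z_1$, it then shows that $G$ normalizes $G_1$. As $\rho\ge5$, the group $G$ is almost simple, so $G_1$ is trivial. Then the Hodge structure is locally constant on $Z_1$, contrary to (1.2)(b). $\square$

**Theorem (1.5)** *Let $U\subset T$ be non-empty and open in the classical topology. There are a point $z\in Z$ over some $t_0\in U$ and a line bundle $\mathcal L$ on $Y_z$ with $\det\pi_*\mathcal L=\Lambda$, such that the component $\gamma\in P$ of $c_1(\mathcal L)$ has the following properties.*

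(i) *$\theta_v\gamma=0$ for some vertical $v\ne0$.*

(ii) *$\theta_w\gamma\cdot\lambda\ne0$ for some $w$.*

(iii) *The point $z$ is isolated among the points over $t_0$ at which $\gamma$ is of type $(1,1)$.*

*Proof.* Regard $F^1$ as a subvariety of $\mathcal P$. It is irreducible of dimension $(p+1)+(\rho-p)=\rho+1$. For $(z,\gamma)\in F^1$, property (1.2)(a) shows that $v\mapsto\theta_v\gamma$ maps the vertical tangent space into the hyperplane $\lambda^\perp\subset P^{0,2}$. Both spaces have dimension $p-1$. So the set $\mathcal H\subset F^1$ on which (i) holds is the zero set of a determinant. The set $\mathcal B\subset F^1$ on which (ii) fails is a subbundle of corank 2, again by (1.2)(a). Thus $\dim\mathcal B=\rho-1$.

**Step 1.** *The set $\mathcal H$ has a point $(z_1,\gamma_1)$ with $z_1$ Hodge generic and over $U$, with $\gamma_1$ real, and with $\gamma_1^2<0$.*

Choose such a $z_1$ and any vertical $v\neq0$. The real linear map $\theta_v:P^{1,1}_{\mathbb R}\to P^{0,2}$ has a non-zero kernel, because $\dim P^{1,1}>2p$. Take $\gamma_1\neq0$ in this kernel. The Hodge index theorem gives $\gamma_1^2<0$.

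**Step 2.** *The set $\mathcal H$ has pure dimension $\rho$.*

We have to show that $\mathcal H\ne F^1$. Take a curve in $T$ that passes through the image of $z_1$ and is smooth there. Let $\mathcal V$ be the part of $F^1$ over this curve. It has dimension $\rho$. By (1.4) the map $\mathrm{pr}:\mathcal V\to P_{\mathbb C}$ is finite near $(z_1,\gamma_1)$, so it is a local isomorphism at some nearby point $(z,\gamma)$. A vertical $v$ with $\theta_v\gamma=0$ gives a tangent vector $(v,0)$ of $\mathcal V$ in the kernel of $d\,\mathrm{pr}$. So $(z,\gamma)\notin\mathcal H$.

**Step 3.** *The choice of an integral class.*

Now (1.4) applies to $\mathcal H$. Hence $\mathrm{pr}$ maps a small neighbourhood of $(z_1,\gamma_1)$ in $\mathcal H$, lying over $U$, finitely onto a ball around $\gamma_1$. The points of $\mathcal B$ in this neighbourhood map to a proper analytic subset of the ball. Its real points are nowhere dense in $P_{\mathbb R}$. So for every $\gamma$ in some non-empty open subset of $P_{\mathbb R}$ there is a $z$ satisfying (i) and (ii).

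Property (iii) holds there too. Otherwise $\gamma$ would stay in $F^1$ along a vertical curve through $z$. The tangent vectors of this curve satisfy $\theta_v\gamma=0$, so it would give a curve in a fibre of $\mathrm{pr}|_{\mathcal H}$.

The three properties are invariant under scaling, so they can be achieved for all $\gamma$ in an open cone. By (1.1), the classes $\alpha\in H^2(Y,\mathbb Z)$ with $\pi_*\alpha=c_1(\Lambda)+\binom r2K$ project onto a translate of a full lattice in $P_{\mathbb R}$. This translate meets the cone. The resulting $\alpha$ is of type $(1,1)$ at $z$, so $\alpha=c_1(\mathcal L)$ for a line bundle $\mathcal L$. Then $c_1(\pi_*\mathcal L)=c_1(\Lambda)$, and this determines the determinant because $S$ is simply connected. $\square$

## §2 The singularities of the moduli space

In this section $S=S_{t_0}$ and $Y=Y_z$ are as in (1.5). For a sheaf on $Y$, multiplication by $y$ gives a map $\varphi$ from its direct image to the twist of that image by $K$.

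**Proposition (2.1)** *The line bundle in (1.5) can be chosen so that $\mathcal F=\pi_*\mathcal L$ is $\mu$-stable and every traceless map $\mathcal F\to\mathcal F(K)$ is a constant multiple of $\varphi$.*

*Proof.* Put $N=\mathcal L^r\otimes\pi^*(\mathrm{Nm}\,\mathcal L)^{-1}$, $\mathcal L_s=\mathcal L\otimes N^s$ and $\mathcal F_s=\pi_*\mathcal L_s$. The line bundle $N$ has class $r\gamma\neq0$ and trivial norm. So replacing $\mathcal L$ by $\mathcal L_s$ multiplies $\gamma$ by $1+rs$ and preserves the conclusions of (1.5). I show that any large $s$ will do.

Let $\hat\pi:\hat Y\to S$ be the normalization of $S$ in the Galois closure, with its maps $\pi_1,\dots,\pi_r$ to $Y$. There is an injection
$$\hat\pi^*\mathcal F_s\to\bigoplus_i\pi_i^*\mathcal L_s .\tag1$$
Locally over $S$ it is the Vandermonde matrix of the $\pi_i^*y$. So its cokernel is killed by the discriminant, whatever $s$ is.

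The classes $N_i=\pi_i^*N$ are orthogonal to $\hat\pi^*\mathrm{Pic}\,S$. They have sum zero and a common square $-a<0$. By (1.2)(c) all products $N_iN_j$ with $i\neq j$ are equal, hence equal to $a/(r-1)$. It follows that $R^2<0$ for each of the classes
$$R=N_i-N_j\quad(i\ne j),\qquad R=\sum_{i\in I}N_i\quad(0<|I|<r).$$

Fix such an $R$, a Cartier class $R_0$ and a constant $b$. I claim that for large $s$ no class $sR+R_0-\hat\pi^*G$ with $G\cdot H\ge b$ is effective. Indeed, the degree of such a class for the ample class $\hat\pi^*H$ is bounded above. If it is effective, this bounds its intersection number with $R$. But that number is $sR^2+R_0R$.

Suppose that $\mathcal G\subset\mathcal F_s$ has rank between $1$ and $r-1$, and slope at least that of $\mathcal F_s$. Then (1) gives a non-zero map $\hat\pi^*\det\mathcal G\to\bigotimes_{i\in I}\pi_i^*\mathcal L_s$ for some $I$ with $|I|=\operatorname{rk}\mathcal G$. The claim excludes this, so $\mathcal F_s$ is $\mu$-stable.

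Now write a map $\psi:\mathcal F_s\to\mathcal F_s(K)$ as a matrix by means of (1). After multiplication by the discriminant, its $(i,j)$ entry is a section of $s(N_i-N_j)+R_0$, with $R_0$ independent of $s$. By the claim the matrix is diagonal. So $\psi$ commutes with $\varphi$, which means that it is $\mathcal O_Y$-linear. Hence
$$\psi\in H^0(Y,\pi^*K)=H^0(S,K)\oplus\mathbb Cy ,$$
and the traceless part of this space is $\mathbb Cy$. $\square$

Fix such an $\mathcal L$ and put $n_0=c_2(\mathcal F)$. Let $C\subset T$ be a smooth irreducible curve through $t_0$, tangent to the image of a vector $w$ as in (1.5)(ii). By (1.2)(a), this excludes only one tangent direction at $t_0$. Let $\tau$ be a local coordinate on $C$ at $t_0$. Write $\overline M_k$ and $M_k$ for the parts of $\overline M(n_0+k)$ and $M(n_0+k)$ over $C$, and put $d=d(n_0+k)$.

For $W$ in the Hilbert scheme $Y^{[k]}$ put
$$\mathcal E_W=\pi_*(\mathcal L\otimes\mathcal I_W).$$
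This is a subsheaf of $\mathcal F$ of colength $k$, so it is $\mu$-stable and defines a point of $\overline M_k$.

**Theorem (2.2)** *For every $k\ge0$ the map $W\mapsto\mathcal E_W$ embeds $Y^{[k]}$ in $\overline M_k$, and $\overline M_k$ is smooth of dimension $d+1$ along the image. Near the image, the critical scheme of $\tau$ is smooth over a local Artin scheme $\mathcal N$, with closed fibre $Y^{[k]}$. The scheme $\mathcal N$ does not depend on $k$, and its length $m$ is at least 2.*

*Proof.* An isomorphism $\mathcal E_W\cong\mathcal E_{W'}$ extends to an automorphism of $\mathcal F$, which is a scalar. So the map is injective.

A traceless map $\mathcal E_W\to\mathcal E_W(K)$ also extends to $\mathcal F$, and $\varphi$ preserves $\mathcal E_W$. By (2.1) and Serre duality, the traceless part $\mathrm{Ext}^2_0(\mathcal E_W,\mathcal E_W)$ has dimension 1. Hence $\mathrm{Ext}^1(\mathcal E_W,\mathcal E_W)$ has dimension $d+1$.

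**Step 1.** *The space $\overline M_k$ is smooth at $\mathcal E_W$.*

The determinant extends over $C$, so all obstructions are traceless. Thus $\overline M_k$ has dimension at least $d+1$ at this point. It suffices to show that $\mathcal E_W$ does not extend to first order in $\tau$, for then the tangent space is $\mathrm{Ext}^1(\mathcal E_W,\mathcal E_W)$.

The vector $w$ defines a first order deformation $\tilde\pi:\tilde Y\to\tilde S$. The relative Hilbert scheme of points is smooth, so $W$ extends to a flat subscheme $\tilde W\subset\tilde Y$. Cover $S$ by affine open sets over whose preimages $\mathcal L$ is trivial, and lift the transition functions to $\tilde Y$. The failure of the cocycle condition is the obstruction class $o\in H^2(\mathcal O_Y)$ of $\mathcal L$. Up to a non-zero constant it equals $\theta_w\gamma$.

The same functions identify the local sheaves $\tilde\pi_*\mathcal I_{\tilde W}$ on overlaps. So the obstruction class of $\mathcal E_W$ is the image of $o$ under
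$$H^2(\pi_*\mathcal O_Y)\to H^2(\mathcal End\,\mathcal E_W)\to\mathrm{Ext}^2(\mathcal E_W,\mathcal E_W).$$
Its pairing with $\varphi$ is $\mathrm{Tr}_{Y/S}(y\,o)\in H^2(K)$, which is the pairing of $o$ with $\lambda$ on $Y$. This is non-zero by (1.5)(ii).

**Step 2.** *The critical scheme parametrizes sheaves with a traceless map.*

Choose a neighbourhood of $Y^{[k]}$ that is smooth of dimension $d+1$ and consists of $\mu$-stable sheaves with $\dim\mathrm{Ext}^2_0\le1$. Let $\Sigma$ be the zero scheme of $d\tau$ in it. Its ideal is the $d$-th Fitting ideal of $\Omega_{\overline M_k/C}$.

Étale locally near a point of $\Sigma$ there is a universal sheaf $\mathbb E$. Its traceless relative Ext groups are computed, compatibly with base change, by a complex $u:\mathcal O^{d+1}\to\mathcal O$ in degrees 1 and 2. By deformation theory,
$$\mathrm{Hom}(\Omega_{\overline M_k/C},J)=\mathrm{Ext}^1_0(\mathbb E,\mathbb E\otimes J)=\ker(u\otimes J)$$
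functorially in the module $J$. So $\Omega_{\overline M_k/C}$ is the cokernel of the transpose ${}^tu$, and $\Sigma$ is the zero scheme of $u$.

By relative duality, after any base change the traceless maps $\mathbb E\to\mathbb E(K)$ form the kernel of ${}^tu$. So a family has, locally on its base, such a map that is non-zero on every fibre if and only if its classifying morphism factors through $\Sigma$. On $\Sigma$ these maps form a line bundle.

Each such map has a characteristic polynomial, which annihilates it. To see this, work on the locally free locus and extend across the complement, which is finite over the base. Let $\Sigma'$ be the scheme of pairs, consisting of a sheaf in $\Sigma$ and a traceless map, whose polynomial is a point of $Z$. The equation $\varepsilon(g_r)=1$ amounts to taking an $r$-th root, so $\Sigma'\to\Sigma$ is étale.

**Step 3.** *The identification of $\Sigma$ near $Y^{[k]}$.*

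Let $\mathcal Y\to Z_C$ be the family of covers over $C$. A family of pairs as in step 2 is the direct image of a unique flat family of torsion free sheaves of rank 1 on the fibres of $\mathcal Y$. The double dual of such a family is a line bundle [Ko, lemma 6.13], so the family is a line bundle tensored with the ideal of a flat family of finite subschemes. Hence $\Sigma'$ is an open subscheme of
$$\coprod_j\ \mathrm{Pic}(\mathcal Y/Z_C)\times_{Z_C}\mathrm{Hilb}^j(\mathcal Y/Z_C).$$

Let $\mathcal N$ be the connected component of the Picard scheme containing $(z,\mathcal L)$. Since $H^1(\mathcal O_Y)=0$, near this point it is a closed subspace of $Z_C$. It is supported where $\gamma$ is of type $(1,1)$, and its tangent spaces are $\{v\mid\theta_v\gamma=0\}$.

By (1.2)(a) and (1.5)(ii), all these tangent vectors are vertical near $z$. So $\tau$ vanishes on the reduced germ, and by (1.5)(iii) the scheme $\mathcal N$ has only one point. By (1.5)(i) it is not reduced.

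Thus $\mathrm{Hilb}^k(\mathcal Y_{\mathcal N}/\mathcal N)$ is a connected component of $\Sigma'$, and it is smooth and proper over $\mathcal N$. Its map to $\Sigma$ is étale and injective, hence an isomorphism onto a connected component. $\square$

Let $\Psi$ and $\Phi$ be the nearby and vanishing cycle functors of $\tau$, and let $h$ be the monodromy (see [Di]). They are normalized so that the stalks of $\Phi\mathbb Q$ compute the reduced cohomology of the Milnor fibres.

**Corollary (2.3)** *Near $Y^{[k]}$ the complex $\Phi\mathbb Q$ is a constant sheaf on $Y^{[k]}$, placed in degree $d-2k$. Its stalk $V_k$ has dimension $m$, and $h$ has trace $(-1)^{d+1}$ on $V_k$. In particular $h$ is not unipotent on $V_k$.*

*Proof.* I use two properties of the constructible function $\nu$ that Behrend [Be, §1] attaches to a scheme. It pulls back under a smooth morphism, up to the sign given by the relative dimension. On the critical scheme of a function on a manifold of dimension $d+1$, it equals $(-1)^d$ times the reduced Euler characteristic of the Milnor fibre.

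For $k=0$, Milnor's theorem on isolated critical points gives $\nu_{\mathcal N}=m$. By (2.2), for every $k$ the perverse sheaf $\Phi\mathbb Q[d]$ on the manifold $Y^{[k]}$ then has Euler characteristic $m$ at all points. So its characteristic cycle is $m$ times the zero section. A perverse sheaf with this characteristic cycle is a local system of rank $m$, shifted by the dimension $2k$. This local system is constant, because $Y$, and hence $Y^{[k]}$, is simply connected.

By A'Campo's theorem [AC], the monodromy of the Milnor fibre at a critical point of a function on a manifold has Lefschetz number zero. So $1+(-1)^d\,\mathrm{tr}(h|V_k)=0$. A unipotent map would have trace $m\ge2$. $\square$

## §3 The cohomology of the moduli space

The fibre over $t_0$ may have many other singularities. They will do no harm, because $Y^{[k]}$ is a connected component of the critical locus and so contributes a direct summand. A prime will denote the part of a vector space or complex on which the eigenvalues of $h$ are different from 1. In particular $\Psi'=\Phi'$.

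Define integers $a_j(k)$ by
$$\sum_{k\ge0}a_j(k)q^k=\prod_{i\ge1}(1-q^i)^{-j}.$$
For $j>0$ one has $\log a_j(k)\sim\pi\sqrt{2jk/3}$. By Göttsche's formula [Gö], $Y^{[k]}$ has no odd cohomology and $\dim H^*(Y^{[k]})=a_c(k)$.

**Proposition (3.1)** *Let $k\ge0$, and let $t\in C\setminus\{t_0\}$ be close enough to $t_0$. Then $H^i(\overline M_t(n_0+k))'$ has the direct summand*
$$H^{i-d+2k}(Y^{[k]})\otimes V_k',\qquad\text{where }V_k'\ne0 .$$
*The same holds for intersection cohomology.*

*Proof.* As $\overline M_k$ is proper over $C$, the space in question is $H^i(\overline M_{t_0}(n_0+k),\Phi'\mathbb Q)$. By (2.2) and (2.3), the set $Y^{[k]}$ is open and closed in the support of $\Phi'\mathbb Q$, and its contribution is the one stated.

For intersection cohomology, replace $\mathbb Q$ by the sum of the intersection complexes of the irreducible components of $\overline M_k$, normalized to be $\mathbb Q$ on the smooth locus. For all but finitely many $t$ this restricts to the corresponding complex on the fibre. Near $Y^{[k]}$ it is just $\mathbb Q$, since $\overline M_k$ is smooth there. $\square$

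To treat vector bundles we have to remove the boundary. Let $M_k^\mu\subset\overline M_k$ be the open set of $\mu$-stable sheaves, and let $\iota:M_k\hookrightarrow\overline M_k$ be the inclusion. Let $Q_k\subset M_k^\mu$ be the compact set of sheaves with double dual $\mathcal F$. It is empty for $k<0$.

Let $\Sigma_k\subset M_k^\mu$ be the closed set where $\mathrm{Ext}^2_0\ne0$. By (2.1), a sheaf in $Q_k$ lies in $\Sigma_k$ exactly when $\varphi$ preserves it. Thus $\Sigma_k\cap Q_k=Y^{[k]}$.

Let $R_{k,l}$ be the relative Quot scheme of pairs $\mathcal E\subset\mathcal E'$, with $\mathcal E'\in M^\mu_{k-l}$ and $\mathcal E'/\mathcal E$ of length $l$. It has two projections
$$M_k^\mu\xleftarrow{\ \alpha\ }R_{k,l}\xrightarrow{\ \beta\ }M^\mu_{k-l},\qquad\text{with}\quad\alpha^{-1}(Q_k)=\beta^{-1}(Q_{k-l}).$$
The map $\beta$ is proper, and so is $\alpha$. Indeed, suppose that in a one-parameter family $\mathcal E$ has a $\mu$-stable limit $\mathcal E_0$. Take a semistable limit $\mathcal E_0'$ of $\mathcal E'$. After rescaling, the inclusions have a non-zero limit $\mathcal E_0\to\mathcal E_0'$. By stability this map is injective. Its cokernel has finite length because the determinants agree, so $\mathcal E'_0$ is $\mu$-stable.

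**Lemma (3.2)** *In a neighbourhood of $Q_k$, the complex $\Psi'\iota_!\mathbb Q$ is supported on $Q_k$.*

*Proof.* By (2.2), each set $\Sigma_j\setminus Q_j$ is closed in $M_j^\mu$. So the finite union
$$\bigcup_l\alpha\,\beta^{-1}(\Sigma_{k-l}\setminus Q_{k-l})$$
is closed in $M^\mu_k$ and disjoint from $Q_k$. Let $\mathcal E\in M_k^\mu$ lie over $t_0$, outside this union and outside $Q_k$. Then
$$H^2(\mathcal End_0\,\mathcal E)=H^2(\mathcal End_0\,\mathcal E^{**})=0 .$$
This group contains the obstructions to extending deformations of the stalks at the singular points of $\mathcal E$ to deformations of $\mathcal E$ (compare [Ar]).

Trivialize $\mathcal S$ over $C$ near those points. Then the germ of $\overline M_k$ at $\mathcal E$ is smooth over the product of $C$ with the versal deformation spaces of the stalks. Local freeness is a condition on the latter factors only. So the pair $(\overline M_k,M_k)$ is locally a product with $C$, and $\Phi\iota_!\mathbb Q$ vanishes at $\mathcal E$. $\square$

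**Proposition (3.3)** *For $k$ and $t$ as in (3.1),*
$$\dim H_c^*(M_t(n_0+k))'\ge\tfrac12\,a_{c-re}(k).$$

*Proof.* For a constructible complex $\mathcal G$ on $M_k^\mu$, let $\sigma_k(\mathcal G)$ be the alternating trace of $1-h$ on $H^*(Q_k,\Psi\mathcal G)$. It is additive in distinguished triangles, and the unipotent part does not contribute. The map $\tau$ is smooth at the points of $Q_k\setminus Y^{[k]}$, so (2.3) gives
$$\sigma_k(\mathbb Q)=\big(1+(-1)^dm\big)\,a_c(k).\tag2$$
The first factor is a non-zero integer. It does not depend on $k$, since the parity of $d$ does not.

Stratify $M_k^\mu$ by the length $l$ of $\mathcal E^{**}/\mathcal E$. The constant sheaf on a stratum, extended by zero, is $R\alpha_*\beta^*\iota_!\mathbb Q$. Nearby cycles commute with proper direct images, so
$$\sigma_k(\mathbb Q)=\sum_{l=0}^k\sigma_{k-l}\big(\iota_!\iota^*R\beta_*\mathbb Q\big).$$

Over $M_{k-l}$, compare $R_{k,l}$ with $M_{k-l}\times_C\mathrm{Quot}(\mathcal O^r,l)$. Both map properly to $M_{k-l}\times_C\mathrm{Sym}^l(\mathcal S/C)$. Over the stratum of cycles with given multiplicities they are locally isomorphic, by trivializing $\mathcal E'$ on an infinitesimal neighbourhood of the support. Changes of trivialization form a connected group, so they act trivially on the cohomology of the fibres. Hence the two maps have isomorphic higher direct images on each stratum.

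In computing $\sigma_{k-l}$ we may therefore replace $R\beta_*\mathbb Q$ by the pull-back from $C$ of the cohomology of $\mathrm{Quot}(\mathcal O^r,l)$. This cohomology is locally constant on $C$, because that Quot scheme is proper over $C$ and locally a product with $C$. The action of the diagonal torus, together with Göttsche's formula, shows that its Euler characteristic is $a_{re}(l)$. So
$$\sigma_k(\mathbb Q)=\sum_{l=0}^ka_{re}(l)\,\sigma_{k-l}(\iota_!\mathbb Q).$$
Dividing generating series and using (2), we get
$$\sigma_k(\iota_!\mathbb Q)=\big(1+(-1)^dm\big)\,a_{c-re}(k).$$

The eigenvalues of $h$ are roots of unity, so each contributes at most 2 to the absolute value of this trace. Thus $H^*(Q_k,\Psi'\iota_!\mathbb Q)$ has dimension at least $\frac12a_{c-re}(k)$. By (3.2) it is a direct summand of $H_c^*(M_t(n_0+k))'$. $\square$

When $r$ is prime to $\Lambda\cdot H$, every semistable sheaf is $\mu$-stable. The *tautological classes* are then the polynomials in the Künneth components of $\mathrm{ch}(\mathbb E)\exp(-c_1(\mathbb E)/r)$, where $\mathbb E$ is a possibly twisted universal sheaf. I now drop the assumption $\dim T=2$ and come to the main theorem.

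**Theorem (3.4)** *Let $\mathcal S\to T$ satisfy (A) and (B), and fix $r\ge2$, $H$ and $\Lambda$. Let $Y$ be a smooth spectral cover of degree $r$ of a fibre. There is an integer $n_0$ such that for very general $t\in T$ and every $n=n_0+k$ with $k\ge0$ the following hold.*

(i) *For every $j$,*
$$b_{d(n)+j}\big(\overline M_t(n)\big)\ \ge\ b_{2k+j}\big(Y^{[k]}\big).$$
*In particular $\dim H^*(\overline M_t(n))\ge a_c(k)$, where $c=re+(r^3-r)K^2$. The same bounds hold for intersection cohomology.*

(ii) *If $r$ is prime to $\Lambda\cdot H$, the bounds of (i) also hold for the quotient of $H^*(\overline M_t(n))$ by the subspace of tautological classes.*

(iii) *$\dim H^*_c(M_t(n))\ge\frac12\,a_{(r^3-r)K^2}(k)$.*

*Moreover, let $U\subset T$ be non-empty and open in the classical topology. For all large $n$ the family $\overline M(n)$ is not topologically locally trivial over $U$.*

*Proof.* For each $n$ there is a dense Zariski open set $T_n\subset T$ over which all the cohomology groups in the statement form local systems. In the coprime case the tautological classes form a local subsystem, because the class defining them exists on the whole family. So it is enough to prove each inequality at one point of $T_n$.

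Choose a point of $U\cap\bigcap_nT_n$ where the Kodaira–Spencer map has rank at least 2. Through it take a smooth irreducible locally closed surface $T'$ that satisfies the assumptions of §1. Apply (1.5) and (2.1) to $T'$ and $U\cap T'$. This gives $t_0\in U$ and $n_0$.

The sets $T'\setminus T_n$ contain only countably many irreducible curves, and we choose $C$ different from all of them. Then for each $n$ a small punctured disc around $t_0$ in $C$ lies in $T_n$. Now (i) and (iii) follow from (3.1) and (3.3).

The tautological classes extend over the whole disc, so $h$ fixes them. They therefore meet the non-unipotent part only in zero, which gives (ii). Finally, $h\ne1$ by (3.1), so the family is not locally trivial at $t_0$. $\square$

**Remark (3.5)** Let $r=2$ and put $\bar\eta(x)=\prod_{i\ge1}(1-x^i)$. In the coprime case, conjecture 1.1 of [GK] gives the virtual Euler characteristic of $\overline M(n)$. After the substitution $x\mapsto-x$, and up to a sign and a constant factor, it is the coefficient of $x^{d(n)}$ in
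$$\bar\eta(x)^{-2K^2}\,\bar\eta(x^2)^{-e}\,\bar\eta(x^4)^{2K^2}.$$
The logarithm of this coefficient is asymptotic to $\pi\sqrt{\frac23(2e+6K^2)n}$, and $2e+6K^2$ is our $c$. So the vanishing cycles of one spectral cover already have the exponential growth of the Vafa–Witten formula. The conjecture is not used in any proof above.

It remains to say where the hypotheses enter. The second parameter in (B) is used only to make $\mathcal N$ non-reduced, which matters when $d$ is odd. If $d$ is even, the trace in (2.3) is $-1$, so $h$ is not unipotent even for $m=1$. One parameter is then enough, with $F^1$ in place of $\mathcal H$ in (1.5). The first parameter is essential to the method, since it supplies the function $\tau$. I do not know whether the bounds hold for rigid surfaces, or for every member of a family.
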